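\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{example}[thm]{Example}
\newtheorem{examples}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\fin}{\hfill$\scriptstyle\blacksquare$}

\begin{document}

\title[Boundary Harnack principle and ultracontractivity]{Boundary Harnack principle and\\ intrinsic ultracontractivity\\ of semialgebraic domains}
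\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bass and Burdzy showed that the boundary Harnack principle and the intrinsic ultracontractivity of the Dirichlet heat semigroup may fail in a bounded domain of $\R^n$ whose twisted cusps are too sharp. Semialgebraic domains have twisted cusps of arbitrarily high order. In general they are not locally subgraphs, and their complements satisfy no capacity density condition.

We settle both questions for all semialgebraic domains, in every dimension and with no restriction on the singularities. More generally, we treat every domain $D\subsetneq\R^n$ that is definable in an o-minimal structure on the real field. First, the global boundary Harnack principle always holds in $D$, for all uniformly elliptic operators with measurable coefficients in divergence or non-divergence form. Second, the Dirichlet heat semigroup of a uniformly elliptic operator in divergence form on $D$ is intrinsically ultracontractive if and only if $\int_0^\infty\rho(r)\,dr<\infty$, where $\rho(r)$ is the radius of the largest ball contained in $D$ whose center has norm $r$.

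Thus, a semialgebraic domain is intrinsically ultracontractive exactly when $|x|\dist(x,\R^n\setminus D)$ tends to $0$ at infinity, and a definable planar domain exactly when its area is finite. We also deduce that the Martin compactification of a bounded definable domain maps continuously onto its Euclidean closure.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A basic problem of potential theory asks in which domains two positive harmonic functions that vanish on a portion of the boundary must do so at the same rate. Throughout, a {\em domain} is a non-empty connected open set $D\subsetneq\R^n$, where $n\geq2$. The classical result is the following \cite{an,da,wu}.

\begin{thm}[Ancona, Dahlberg, Wu]\label{adw}
Let $D$ be a bounded Lipschitz domain, $x_0\in D$, $V\subset\R^n$ an open set and $K\subset V$ a compact set. There exists $C>0$ such that
\begin{equation}\label{bh}
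\frac{u(x)}{u(x_0)}\leq C\,\frac{v(x)}{v(x_0)}\qquad\text{for each $x\in K\cap D$,}
\end{equation}
whenever $u,v$ are positive harmonic functions on $D$ that vanish on $V\cap\partial D$.
\end{thm}

This property is called the {\em (global) boundary Harnack principle}. It was extended to non-tangentially accessible domains by Jerison and Kenig \cite{jk} and to uniform domains by Aikawa \cite{ai1}.

Its counterpart for the heat equation was introduced by Davies and Simon \cite{ds}. Let $p_t(x,y)$ be the Dirichlet heat kernel of $D$. The heat semigroup is {\em intrinsically ultracontractive} if the bottom of the spectrum is an eigenvalue, with a positive eigenfunction $\varphi\in L^2(D)$, and for each $t>0$ there exists $C_t>0$ such that
\begin{equation}\label{iu}
p_t(x,y)\leq C_t\,\varphi(x)\varphi(y)\qquad\text{for all $x,y\in D$.}
\end{equation}
The problem of recognizing this property from the shape of $D$ goes back to \cite{ds}. There are bounded domains that do not have it \cite{ds} and planar domains of infinite area that do \cite{dv}. Ba\~nuelos and Davis \cite{bd} solved the problem for planar domains bounded by graphs of functions.

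For domains with cusps both properties depend in general on the order of the cusps. Roughly speaking, a domain is {\em twisted H\"older of order $\alpha$} if each of its points is joined to a base point by a possibly curved horn whose width at distance $t$ from the tip is at least a constant multiple of $t^{1/\alpha}$, and if its complement is large enough in the sense of capacity. Bass and Burdzy proved that in these domains the boundary Harnack principle holds if $\alpha>\frac12$ and may fail if $\alpha<\frac12$, see \cite{bb1}. The corresponding threshold for intrinsic ultracontractivity is $\frac13$, see \cite{bb2}. If the boundary is locally the graph of a H\"older function, the boundary Harnack principle holds for every exponent in the divergence form case \cite{bbb}, but it may fail for small exponents in the non-divergence form case \cite{bb3}.

\subsection{Definable setting}
A subset of $\R^n$ is {\em semialgebraic} if it is a finite union of solution sets of finite systems of polynomial equations and inequalities. We work more generally with the sets that are {\em definable} in a fixed o-minimal structure on the real field \cite{vdd}. For suitable choices of the structure this covers the semialgebraic sets, the bounded subanalytic sets and the sets described by means of polynomials and exponentials.

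The hypotheses recalled above fail for very simple definable domains. For instance, $\{0<x_1<1,\ |x_2-x_1^2|<x_1^{10}\}$ is not a subgraph near the origin and has a cusp of order $\frac1{10}$. Replacing $x_1^{10}$ by $e^{-1/x_1}$ we get a cusp sharper than every power. In higher dimension, thin horns and thin sheets of different orders may meet along a singular set, and the complement of the domain may be thin as well. The regular boundary points and the Poincar\'e inequality of subanalytic domains have been studied in \cite{ka} and \cite{vv}. To the best of our knowledge, it has remained open whether \eqref{bh} and \eqref{iu} hold in every bounded semialgebraic domain of dimension $n\geq3$, even for the Laplacian.

Fix $\Lambda\geq1$ and a measurable field $a$ of symmetric $n\times n$ matrices on $\R^n$ with eigenvalues in $[\Lambda^{-1},\Lambda]$. We consider the operators
$$
Lu:=\dv(a\nabla u)\qquad\text{and}\qquad Lu:=\tr(a\nabla^2u).
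$$
A {\em solution} is a continuous function $u$ with $Lu=0$. It is a weak solution of class $W^{1,2}_{\rm loc}$ in the first case and a strong solution of class $W^{2,n}_{\rm loc}$ in the second. A set is {\em exceptional} if it is polar in the first case, and if it is empty in the second. A positive solution $u$ on $D$ {\em vanishes on $V\cap\partial D$} if it is bounded on $D\cap K$ for each compact set $K\subset V$ and it tends to $0$ at each point of $V\cap\partial D$ outside an exceptional set.

\subsection{Boundary Harnack principle for definable domains}
Our first result shows that definability can replace all the usual regularity assumptions.

\begin{thm}[Boundary Harnack principle]\label{main1}
Let $D\subset\R^n$ be a definable domain, $x_0\in D$, $V\subset\R^n$ an open set and $K\subset V$ a compact set. There exists $C>0$, depending only on $D,x_0,V,K$ and $\Lambda$, such that \eqref{bh} holds whenever:
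\begin{itemize}
\item[(i)] $L$ is an operator as above, in divergence or non-divergence form,
\item[(ii)] $u$ and $v$ are positive solutions on $D$,
\item[(iii)] $u$ vanishes on $V\cap\partial D$.
\end{itemize}
\end{thm}

\begin{remarks}
(i) No boundary condition is imposed on $v$. The choice $v=1$ gives the Carleson estimate $u\leq Cu(x_0)$ on $K\cap D$. If both functions vanish on $V\cap\partial D$, their quotient is bounded above and below there.

(ii) If $B$ is a ball, $D\cap B$ has finitely many connected components and they are definable. Thus, the theorem also applies, one component at a time, to solutions that are only defined on $D\cap B$.\fin
\end{remarks}

\subsection{Intrinsic ultracontractivity of definable domains}
Denote
$$
\delta(x):=\dist(x,\R^n\setminus D)\qquad\text{and}\qquad\rho(r):=\max\{\delta(x):\ |x|=r\}.
$$
Our second result solves the recognition problem in the definable category.

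\begin{thm}[Intrinsic ultracontractivity]\label{main2}
Let $D\subset\R^n$ be a definable domain and let $L$ be an operator as above in divergence form. The following assertions are equivalent:
\begin{itemize}
\item[(i)] The Dirichlet heat semigroup of $L$ on $D$ is intrinsically ultracontractive.
\item[(ii)] $\int_0^\infty\rho(r)\,dr<\infty$.
\end{itemize}
In particular, {\rm(i)} does not depend on $L$ and holds for every bounded definable domain.
\end{thm}

\begin{remark}
Intrinsic ultracontractivity implies that the expected lifetimes of all conditioned diffusions in $D$ are uniformly bounded \cite{ba}. Hence the bounded domains with infinite conditioned lifetime found by Cranston and McConnell \cite{cm} have no definable counterpart.\fin
\end{remark}

\subsubsection{Ascent of the distance function}
The iterations that prove Theorem \ref{main1} and the implication (ii)$\Rightarrow$(i) of Theorem \ref{main2} are versions of the box argument of Bass and Burdzy \cite{bb1,bb2}, see also \cite{dss}. The closest earlier works are \cite{ba,bbb}, which assume a growth condition on the quasihyperbolic distance together with a capacity condition, and Aikawa's article \cite{ai2}. For the Laplacian, Aikawa gives sufficient integral conditions for both properties in terms of the capacitary width of the sublevel sets of the Green function.

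We show that integral conditions of this kind follow from the finiteness of the length of one definable curve. This curve selects in each level set of $\delta$ a point where $\delta$ grows almost as slowly as possible. Such curves come from Kurdyka's proof of the gradient inequality \cite{ku}, see also \cite{dk} and the non-smooth versions in \cite{bdls,io}. The capacity condition is replaced by the porosity of $\partial D$. The implication (i)$\Rightarrow$(ii) needs in addition a finer estimate on large spheres (Lemma \ref{cheap}) and an iteration that runs towards infinity.

\subsection{Applications}
We derive two consequences of the main results.

\subsubsection{Martin compactification}
In an arbitrary domain a point of the Martin boundary need not correspond to a single point of the Euclidean boundary.

\begin{cor}\label{martin}
Let $D$ be a bounded definable domain. The identity of $D$ extends to a continuous surjective map from the Martin compactification of $D$ for the Laplacian onto $\ol D$.
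\end{cor}

The fibers of this map may be infinite (Example \ref{balls}), and we do not determine them.

\subsubsection{Semialgebraic and planar domains}
In these two cases the criterion becomes simpler.

\begin{cor}\label{simple}
Let $L$ be an operator in divergence form and $D\subset\R^n$ a domain.
\begin{itemize}
\item[(i)] If $D$ is semialgebraic, the heat semigroup is intrinsically ultracontractive if and only if $|x|\delta(x)\to0$ as $|x|\to\infty$.
\item[(ii)] If $D$ is definable and $n=2$, the heat semigroup is intrinsically ultracontractive if and only if $D$ has finite area.
\end{itemize}
\end{cor}

The condition in (i) is a first order sentence. Thus, by Tarski's theorem, intrinsic ultracontractivity is decidable for semialgebraic domains described by polynomials with rational coefficients.

\subsection{Structure of the article}
Section \ref{s2} states the known results that we use. Section \ref{s3} contains all the geometry: the porosity of the boundary and the estimates for the quasihyperbolic distance. Theorem \ref{main1} and Corollary \ref{martin} are proved in Section \ref{s4}, and Theorem \ref{main2} and Corollary \ref{simple} in Section \ref{s5}.

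\section{Preliminary results}\label{s2}

We fix a domain $D\subset\R^n$ and a point $x_0\in D$. The open ball of center $x$ and radius $r$ is $B(x,r)$. The letters $c,C$ denote positive constants that may change from line to line. For $\veps>0$ we put
$$
U_\veps:=\{0<\delta<\veps\}\subset D.
$$
The domain is {\em quasi-bounded} if $\delta(x)\to0$ as $|x|\to\infty$, that is, if $\{\delta\geq s\}$ is compact for each $s>0$.

\subsection{Definable families}
We need the following properties of o-minimal structures.

\begin{fact}[{\cite[Chs. 3, 4, 6, 7]{vdd}}]\label{omin}
\begin{itemize}
\item[(i)] A definable set has finitely many connected components, which are definable. In a definable family their number is bounded.
\item[(ii)] The boundary of a definable subset of $\R^n$ has dimension less than $n$, so it has Lebesgue measure zero.
\item[(iii)] Each definable family of non-empty sets has a definable selection.
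\item[(iv)] Let $f_b:I_b\to\R$, where $I_b\subset\R$, be a definable family of functions. There exists a definable family of finite sets $Z_b\subset\R$ such that each connected component of $\R\setminus Z_b$ is either disjoint from $I_b$ or contained in $I_b$, and in the latter case $f_b$ is monotone and of class $\mathcal C^1$ on it.
\end{itemize}
\end{fact}

In particular, a definable function of $r$ is monotone for large $r$, and a definable condition on $r$ is either true for all large $r$ or false for all large $r$.

\subsection{Harnack's inequality and the growth lemma}
The {\em quasihyperbolic distance} from $x_0$ to $x\in D$ is
$$
k(x):=\inf_\Gamma\int_\Gamma\frac{|dz|}{\delta(z)},
$$
where $\Gamma$ runs over the rectifiable curves in $D$ that join $x_0$ to $x$. Using segments we obtain
\begin{equation}\label{lip}
|k(y)-k(x)|\leq\frac{|y-x|}{\delta(x)-|y-x|}\qquad\text{if $|y-x|<\delta(x)$.}
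\end{equation}
An arc that starts at $z$ and has quasihyperbolic length at most $\frac14$ is contained in $B(z,\delta(z)/2)$. Thus, Harnack's inequality \cite[Thm. 8.20, Cor. 9.25]{gt} yields the following.

\begin{fact}\label{harnack}
There exists $C=C(n,\Lambda)$ such that each positive solution $u$ on $D$ satisfies $|\log u(x)-\log u(x_0)|\leq C(1+k(x))$. If $L$ is in divergence form, $\lambda\geq0$ and $\delta$ is bounded, the same holds for the positive solutions of $Lu+\lambda u=0$, with a constant that depends also on $\lambda\sup\delta^2$.
\end{fact}

The next result is a standard consequence of the weak Harnack inequality.

\begin{fact}[Growth lemma, {\cite{la}, \cite[Thms. 8.18, 9.22, 9.27]{gt}}]\label{growth}
For each $c_0\in(0,1)$ there exists $\theta=\theta(n,\Lambda,c_0)\in(0,1)$ with the following property. Let $U\subset\R^n$ be open, let $x\in U$ and assume that $B(x,r)\setminus U$ contains a ball of radius $c_0r$. Let $w$ be a solution on $U\cap B(x,2r)$, bounded above, whose upper limit is $\leq0$ at each point of $\partial U\cap B(x,2r)$ outside an exceptional set. Then $w(x)\leq\theta\sup_{U\cap B(x,2r)}w^+$.
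\end{fact}

\subsection{Diffusions}
Let $L$ be in divergence form.

\begin{fact}[\cite{ar,st}]\label{gauss}
The operator $L$ generates a strong Markov process $(X_t,\PP_x)_{x\in\R^n}$ with continuous paths. Its transition density $q_t$ satisfies
$$
ct^{-n/2}e^{-C|x-y|^2/t}\leq q_t(x,y)\leq Ct^{-n/2}e^{-c|x-y|^2/t}.
$$
Moreover, for all $\ell,t>0$,
\begin{equation}\label{disp}
\PP_x\Big(\sup_{s\leq t}|X_s-x|\geq\ell\Big)\leq Ce^{-c\ell^2/t}.
\end{equation}
\end{fact}

Let $\tau$ be the exit time from $D$. The Dirichlet heat semigroup is $P_tf(x)=\EE_x[f(X_t);\,t<\tau]$, and its kernel satisfies $p_t\leq q_t$.

\begin{fact}[{\cite[Thm. 3.2]{ds}}]\label{lower}
If $P_t$ is intrinsically ultracontractive, for each $t>0$ there exists $c_t>0$ such that $p_t(x,y)\geq c_t\varphi(x)\varphi(y)$ for all $x,y\in D$.
\end{fact}

\section{Ascent of the distance function}\label{s3}

From now on $D$ is definable.

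\subsection{Porosity of the boundary}
The first lemma is a case of the entropy bounds of Vitushkin and Ivanov, see \cite{yc}. Its proof is short, so we include it. All cubes are closed and have sides parallel to the axes.

\begin{lem}\label{cover}
There exists $C>0$ such that, for each cube $Q$ of side $\ell$ and each integer $m\geq1$, the set $\partial D\cap Q$ is covered by at most $Cm^{n-1}$ cubes of side $\ell/m$.
\end{lem}
\begin{proof}
By Fact \ref{omin}(i) there exists $N$ such that the intersection of $\partial D$ with any affine subspace has at most $N$ connected components. By Fact \ref{omin}(ii) we can choose a cubical grid of mesh $\ell/m$ with no vertex on $\partial D$. Suppose that a cube of the grid meets $\partial D\cap Q$, and let $F$ be a face of this cube that meets $\partial D$ and has the least possible dimension $j$. Then $j\geq1$ and the relative boundary of $F$ does not meet $\partial D$. Consequently, the relative interior of $F$ contains a connected component of the intersection of $\partial D$ with the affine span of $F$.

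There are at most $\binom nj(m+3)^{n-j}$ possible spans of dimension $j$. Each of them contains at most $N$ such faces, and each face belongs to at most $2^n$ cubes. As $j\geq1$, the bound follows.
\end{proof}

\begin{lem}[Porosity]\label{porous}
There exists $c_0\in(0,1)$ such that, for each $\veps>0$, each ball of radius $\veps/c_0$ contains a ball of radius $\veps$ that does not meet $U_\veps$.
\end{lem}
\begin{proof}
Given $B(x,r)$, let $Q$ be the cube of center $x$ and side $\ell:=r/\sqrt n$, and let $Q'$ be the concentric cube of side $\ell/2$. Enlarge by the factor $3$ the cubes provided by Lemma \ref{cover}. Their total volume is at most $3^nC\ell^n/m$. Fix $m\geq4$, independent of $x$ and $r$, such that this is less than the volume of $Q'$, and pick $y\in Q'$ outside the enlarged cubes. The ball $B(y,\ell/m)\subset Q\subset B(x,r)$ does not meet $\partial D$. Thus, $B(y,\ell/(2m))$ is contained either in $\R^n\setminus D$ or in $\{\delta\geq\ell/(2m)\}$. It is enough to take $c_0:=1/(2m\sqrt n)$.
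\end{proof}

\subsection{Curves of slowest ascent}
We compare the quasihyperbolic distance with an integral along a single curve. The statement is given for families because we will apply it both to $D$ and to its intersections with spheres.

\begin{lem}\label{ascent}
Let $\{Y_b\}$ be a definable family of subsets of $D$ such that $Y_b\cap\{\delta\geq s\}$ is compact for each $b$ and each $s>0$. There exist definable families of finite sets $Z_b\subset(0,\infty)$ and of maps $\gamma_b:\delta(Y_b)\to Y_b$ with $\delta(\gamma_b(s))=s$ such that:
\begin{itemize}
\item[(i)] Each connected component $J$ of $(0,\infty)\setminus Z_b$ is either disjoint from $\delta(Y_b)$ or contained in $\delta(Y_b)$.
\item[(ii)] In the latter case the coordinates of $\gamma_b$ are monotone and of class $\mathcal C^1$ on $J$, and for all $s<t$ in $J$
\begin{equation}\label{talweg}
\max_{Y_b\cap\{s\leq\delta\leq t\}}k\ \leq\ \max_{Y_b\cap\{\delta=t\}}k+4\int_s^t\frac{|\gamma_b'(z)|}{z}\,dz.
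\end{equation}
\end{itemize}
\end{lem}
\begin{proof}
For $x\in Y_b$ consider the ascending slope
$$
m_b(x):=\limsup_{Y_b\setminus\{x\}\ni y\to x}\frac{(\delta(y)-\delta(x))^+}{|y-x|}\in[0,1],
$$
with $m_b(x):=0$ if $x$ is isolated in $Y_b$. For $s\in\delta(Y_b)$ let $\mu_b(s)$ be the infimum of $m_b$ on $Y_b\cap\{\delta=s\}$. Both families of functions are definable. If $\beta$ maps an interval to $Y_b$, satisfies $\delta(\beta(s))=s$ and is differentiable at an interior point $s$, the definition of the slope gives
\begin{equation}\label{slope}
m_b(\beta(s))\,|\beta'(s)|\geq1.
\end{equation}

We claim: {\em $\mu_b$ has finitely many zeros.} Otherwise, it vanishes on a compact interval $I\subset\delta(Y_b)$ of positive length. By Fact \ref{omin}(iii) there exists a definable family of maps $\beta_\veps:I\to Y_b$, for $\veps>0$, such that $\delta(\beta_\veps(s))=s$ and $m_b(\beta_\veps(s))<\veps$. By \eqref{slope} we have $|\beta_\veps'|>1/\veps$ outside a finite set. On the other hand, the maps $\beta_\veps$ take values in a fixed compact set. By Fact \ref{omin}(i) and (iv) their coordinates are piecewise monotone, with a number of pieces bounded independently of $\veps$. Hence $\int_I|\beta'_\veps|$ stays bounded as $\veps\to0$, which is a contradiction.

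Choose $\gamma_b(s)\in Y_b\cap\{\delta=s\}$ definably, in such a way that $m_b(\gamma_b(s))\leq2\mu_b(s)$ whenever $\mu_b(s)>0$. By Fact \ref{omin}(iv) there exists a definable family of finite sets $Z_b$, containing the zeros of $\mu_b$, for which (i) and the first part of (ii) hold. Let $J\subset\delta(Y_b)$ be as in (ii). By \eqref{slope},
\begin{equation}\label{kl}
m_b(x)\,|\gamma_b'(\delta(x))|\geq\tfrac12\qquad\text{for each $x\in Y_b$ with $\delta(x)\in J$.}
\end{equation}

Let $x$ be a point at which the continuous function
$$
F(y):=k(y)-4\int_{\delta(y)}^t\frac{|\gamma_b'(z)|}{z}\,dz
$$
attains its maximum on the compact set $Y_b\cap\{s\leq\delta\leq t\}$. To prove \eqref{talweg} it suffices to check that $\delta(x)=t$. Suppose $\delta(x)<t$. As $m_b(x)>0$, there exist points $y_i\to x$ of that compact set such that $(\delta(y_i)-\delta(x))/|y_i-x|\to m_b(x)$. By \eqref{lip} and \eqref{kl},
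$$
\liminf_{i\to\infty}\frac{F(y_i)-F(x)}{|y_i-x|}\geq\frac{4m_b(x)|\gamma_b'(\delta(x))|-1}{\delta(x)}\geq\frac1{\delta(x)}>0.
$$
This contradicts the choice of $x$.
\end{proof}

\subsection{Growth of the quasihyperbolic distance}
If $D$ is quasi-bounded, we define for small $s>0$ the non-increasing functions
$$
\kappa(s):=\max\{k(x):\ \delta(x)\geq s\}\qquad\text{and}\qquad R(s):=\max\{|x|:\ \delta(x)\geq s\}.
$$

\begin{lem}\label{dini}
Let $D$ be quasi-bounded. There exist $s_0,C>0$ such that:
\begin{itemize}
\item[(i)] $\kappa(s)\leq C(1+R(s))/s$ for $0<s\leq s_0$.
\item[(ii)] If $D$ is bounded, then $\int_0^{s_0}\kappa(s)\,ds<\infty$.
\item[(iii)] If $\int_0^\infty\rho(r)\,dr<\infty$, then $\int_0^{s_0}s\kappa(s)\,ds<\infty$.
\end{itemize}
\end{lem}
\begin{proof}
Apply Lemma \ref{ascent} to the single set $D$ to obtain $Z$ and $\gamma$. As $\delta(D)$ is an interval with infimum $0$, we can choose $s_0$ such that $(0,s_0]\subset\delta(D)\setminus Z$. By \eqref{talweg},
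\begin{equation}\label{kap}
\kappa(s)\leq\kappa(s_0)+4\int_s^{s_0}\frac{|\gamma'(z)|}{z}\,dz.
\end{equation}
The coordinates of $\gamma$ are monotone on $[s,s_0]$, and their absolute values are at most $R(s)$ there. Thus, $\int_s^{s_0}|\gamma'|\leq2nR(s)$, which gives (i). If $D$ is bounded, Fubini's theorem yields
$$
\int_0^{s_0}\int_s^{s_0}\frac{|\gamma'(z)|}{z}\,dz\,ds=\int_0^{s_0}|\gamma'(z)|\,dz<\infty,
$$
which gives (ii).

Assume that $\rho$ is integrable. Being definable, it is non-increasing on some interval $[r_0,\infty)$. Consequently, $R(s)-r_0$ is at most the length of $\{r\geq r_0:\ \rho(r)\geq s\}$. It follows that $\int_0^{s_0}R\leq r_0s_0+\int_{r_0}^\infty\rho<\infty$, so (iii) is a consequence of (i).
\end{proof}

The next lemma concerns the points whose distance to the boundary is at least a fraction $\eta$ of the largest one on their sphere. What matters is that the factor $\zeta$ can be made arbitrarily small.

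\begin{lem}\label{cheap}
Assume that $D$ is unbounded and that $r\rho(r)\to0$ as $r\to\infty$. For each $\zeta>0$ there exist $\eta\in(0,1)$ and $r_1>0$ such that
$$
k(x)\leq\zeta\,\frac{r}{\eta\rho(r)}\qquad\text{whenever $|x|=r\geq r_1$ and $\delta(x)\geq\eta\rho(r)$.}
$$
\end{lem}
\begin{proof}
For large $r$ the function $r\rho(r)$ is positive, because $D$ is connected and unbounded, and it is non-increasing. Apply Lemma \ref{ascent} to the family $Y_r:=D\cap\{|x|=r\}$. For large $r$ the elements of $Z_r$ are given by finitely many definable functions $z_i(r)$, and each quotient $z_i(r)/\rho(r)$ has a limit in $[0,\infty]$. Fix $\eta_*\in(0,1)$ smaller than all the non-zero limits.

If $r$ is large and $r'>r/\eta_*$, then $\rho(r')\leq r\rho(r)/r'<\eta_*\rho(r)$. Thus, $R(\eta_*\rho(r))\leq r/\eta_*$. By Lemma \ref{dini}(i) there exists $C_*>0$ such that
\begin{equation}\label{wide}
\kappa(\eta_*\rho(r))\leq C_*\frac r{\rho(r)}\qquad\text{for large $r$.}
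\end{equation}

Let $N\geq2$ be an integer and put $\eta_m:=\eta_*N^{-m}$ for $0\leq m\leq N$. By the choice of $\eta_*$, the interval $J_r:=[\eta_N\rho(r),\eta_*\rho(r)]$ does not meet $Z_r$ for large $r$. There are two cases.

\noindent{\sc Case 1.} {\em $J_r\cap\delta(Y_r)=\varnothing$ for all large $r$.} Take $\eta:=\eta_1$. Each $x\in Y_r$ with $\delta(x)\geq\eta\rho(r)$ satisfies $\delta(x)\geq\eta_*\rho(r)$, so $k(x)\leq\kappa(\eta_*\rho(r))$.

\noindent{\sc Case 2.} {\em $J_r\subset\delta(Y_r)$ for all large $r$.} The coordinates of $\gamma_r$ are monotone on $J_r$ and take values in $[-r,r]$. Hence the definable functions
$$
\ell_m(r):=\|\gamma_r(\eta_{m-1}\rho(r))-\gamma_r(\eta_m\rho(r))\|_1\qquad(1\leq m\leq N)
$$
have sum at most $2nr$, and $\ell_m(r)$ bounds the length of $\gamma_r$ on $[\eta_m\rho(r),\eta_{m-1}\rho(r)]$. For each large $r$ some $m$ satisfies $\ell_m(r)\leq2nr/N$. By definability, one index $m$ serves for all large $r$. Take $\eta:=\eta_m$. Splitting the integral at $\eta_{m-1}\rho(r)=N\eta\rho(r)$, we get
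$$
\int_{\eta\rho(r)}^{\eta_*\rho(r)}\frac{|\gamma_r'(z)|}{z}\,dz\leq\frac{2nr/N}{\eta\rho(r)}+\frac{2nr}{N\eta\rho(r)}=\frac{4n}N\cdot\frac r{\eta\rho(r)}.
$$

In both cases $\eta\leq1/N$. By \eqref{talweg} and \eqref{wide}, if $r$ is large, each $x\in Y_r$ with $\delta(x)\geq\eta\rho(r)$ satisfies
$$
k(x)\leq\frac{C_*+16n}{N}\cdot\frac r{\eta\rho(r)}.
$$
As $C_*$ does not depend on $N$, it remains to choose $N\geq(C_*+16n)/\zeta$.
\end{proof}

\section{Boundary Harnack principle for definable domains}\label{s4}

Let $c_0$ be the constant of Lemma \ref{porous} and $\theta$ the corresponding constant of Fact \ref{growth}.

\subsection{Decay near the boundary}
A solution that is non-positive away from the boundary decays exponentially along the layer $U_\veps$.

\begin{lem}\label{decay}
Let $x\in D$, $\veps>0$, let $N\geq1$ be an integer and put $B:=B(x,2N\veps/c_0)$. Let $w$ be a solution on $D\cap B$, bounded above, whose upper limit is $\leq0$ at each point of $B\cap\partial D$ outside an exceptional set. If $w\leq0$ on $B\cap\{\delta\geq\veps\}$, then $w(x)\leq\theta^N\sup_{D\cap B}w^+$.
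\end{lem}
\begin{proof}
Put $r:=\veps/c_0$ and let $y\in D$ be such that $B(y,2r)\subset B$. We have
$$
w^+(y)\leq\theta\sup_{D\cap B(y,2r)}w^+.
$$
Indeed, this is clear if $\delta(y)\geq\veps$. Otherwise, it follows from Lemma \ref{porous} and Fact \ref{growth} applied to $U_\veps$, whose boundary is contained in $\partial D\cup\{\delta=\veps\}$. Now iterate this inequality $N$ times.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}[Proof of Theorem {\em\ref{main1}}]
We divide the proof into four steps.

\noindent{\sc Step 1. Reduction to bounded domains.} Let $B$ be a ball that contains $K$. The set $D\cap B$ has finitely many connected components $D'$. They are bounded definable domains, and $V\cap B\cap\partial D'\subset V\cap\partial D$. Choose a base point in each of them. By Fact \ref{harnack} the values of $u$ and $v$ at these points are comparable with $u(x_0)$ and $v(x_0)$. Thus, it is enough to prove the statement for each $D'$, with $V\cap B$ in place of $V$. We assume from now on that $D$ is bounded, that $K\cap D\neq\varnothing$ and that $u(x_0)=v(x_0)=1$.

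\noindent{\sc Step 2. Choice of the scales.} Denote $K_t:=\{x:\ \dist(x,K)<t\}$ and fix $d>0$ such that $\ol{K_{3d}}\subset V$. For $j\geq1$ put
$$
\veps_j:=2^{-j}s_0,\qquad D_j:=\{\delta\geq\veps_j\},\qquad\kappa_j:=C(1+\kappa(\veps_j)),
$$
where $s_0$ comes from Lemma \ref{dini} and $C$ from Fact \ref{harnack}. Then
\begin{equation}\label{inner}
e^{-\kappa_j}\leq u,v\leq e^{\kappa_j}\qquad\text{on $D_j$.}
\end{equation}
Let $N_j$ be the least positive integer such that $\theta^{N_j}\leq2^{-j}e^{-\kappa_{j+1}}$, and put $\ell_j:=2N_j\veps_j/c_0$. We have $\ell_j\leq C\veps_j(j+\kappa_{j+1})$. As $\kappa$ is non-increasing, Lemma \ref{dini}(ii) shows that $\sum_j\ell_j<\infty$. Fix $p\geq1$ such that $\sum_{j\geq p}\ell_j<d$. None of these choices depends on $u$, $v$ or the coefficients of $L$.

\noindent{\sc Step 3. Carleson estimate.} We claim: {\em $u\leq M:=2e^{\kappa_p}$ on $D\cap K_{2d}$.}

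For $j\geq p$ let $t_j:=2d+\sum_{p\leq i<j}\ell_i<3d$, and let $M_j$ be the supremum of $u$ on $D\cap K_{t_j}$. The sequence $M_j$ is bounded, because $u$ is bounded on $D\cap K_{3d}$. By \eqref{inner} we can apply Lemma \ref{decay} to $w:=u-e^{\kappa_j}$ on the balls $B(x,\ell_j)$ with $x\in D\cap K_{t_j}$. We obtain
$$
M_j\leq e^{\kappa_j}+2^{-j}e^{-\kappa_{j+1}}M_{j+1}.
$$
Thus, the bounded sequence $m_j:=e^{-\kappa_j}M_j$ satisfies $m_j\leq1+\frac12m_{j+1}$. Iterating, we find $m_p\leq2$, as claimed.

\noindent{\sc Step 4. Comparison.} For $j\geq p$ let $t'_j:=2d-\sum_{p\leq i<j}\ell_i>d$. Define $A_p:=e^{2\kappa_p}$ and $A_{j+1}:=A_j+2^{-j}M$. We claim: {\em $u\leq A_jv$ on $D_j\cap K_{t_j'}$ for each $j\geq p$.}

For $j=p$ this follows from \eqref{inner}. Assume it for $j$ and pick $x\in D_{j+1}\cap K_{t'_{j+1}}$. The ball $B(x,\ell_j)$ is contained in $K_{t_j'}$, so Lemma \ref{decay} applies on this ball to $w:=u-A_jv$. By {\sc Step 3} we have $w\leq M$ there. Consequently,
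$$
u(x)-A_jv(x)\leq2^{-j}e^{-\kappa_{j+1}}M\leq2^{-j}Mv(x),
$$
which is the claim for $j+1$.

Each point of $D\cap K$ belongs to $D_j\cap K_{t_j'}$ for large $j$, and $A_j\leq A_p+M$ for all $j$. We conclude that $u\leq(e^{2\kappa_p}+2e^{\kappa_p})v$ on $D\cap K$.
\end{proof}

\begin{remark}
If $D$ is bounded and semialgebraic, the integrable function $|\gamma'(s)|$ is asymptotic to a multiple of a power of $s$. Thus, \eqref{kap} gives $\kappa(s)\leq Cs^{-\alpha}$ for some $\alpha\in(0,1)$, and $\sum_{j\geq p}\ell_j\leq C\veps_p^{1-\alpha}$. For $d\leq1$ the constant in \eqref{bh} is therefore at most $\exp(Cd^{-\alpha/(1-\alpha)})$, where $C$ does not depend on $K$ and $V$.\fin
\end{remark}

\subsection{Application 1: Martin compactification}

\begin{proof}[Proof of Corollary {\em\ref{martin}}]
Let $G$ be the Green function of $D$. A point of the Martin boundary is a locally uniform limit $H$ of functions $H_i:=G(\cdot,y_i)/G(x_0,y_i)$, where the sequence $y_i$ leaves every compact subset of $D$. It is a positive harmonic function with $H(x_0)=1$. Passing to a subsequence, we may assume that $y_i$ converges to a point $\xi\in\partial D$. In that case we say that $H$ {\em lies over} $\xi$.

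Pick $\xi'\in\partial D\setminus\{\xi\}$ and $r>0$ such that the closure of $B:=B(\xi',2r)$ contains neither $\xi$ nor $x_0$. For large $i$ the functions $H_i$ and $G(\cdot,x_0)$ are positive and harmonic on $D\cap B$, and $H_i$ vanishes on $B\cap\partial D$. Apply Theorem \ref{main1} to the finitely many connected components of $D\cap B$. At their base points the values of $H_i$ converge. Letting $i\to\infty$, we obtain $H\leq CG(\cdot,x_0)$ on $D\cap B(\xi',r)$.

Suppose that $H$ lies over two different points. Then such an inequality holds near every point of $\partial D$. Hence $H$ is bounded and tends to $0$ at the boundary outside a polar set. By the maximum principle $H=0$, which is false. Thus, $H$ lies over a unique point $\pi(H)$, and every sequence of $D$ that converges to $H$ in the Martin compactification converges to $\pi(H)$ in $\R^n$. As the Martin compactification is metrizable and $D$ is dense in it, the extension of the identity by $\pi$ is continuous. Its image is compact and contains $D$, so it equals $\ol D$.
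\end{proof}

\begin{example}\label{balls}
The region between two internally tangent spheres is semialgebraic. An inversion centered at the point of tangency, followed by a similarity, transforms it into the slab $\R^{n-1}\times(0,1)$. As is well known, the functions $e^{\pi\langle\omega,x'\rangle}\sin(\pi x_n)$, with $\omega\in\R^{n-1}$ a unit vector, are minimal positive harmonic functions on the slab. Consequently, a whole $(n-2)$-dimensional sphere of Martin points lies over the point of tangency.\fin
\end{example}

\section{Intrinsic ultracontractivity of definable domains}\label{s5}

In this section $L$ is in divergence form.

\subsection{Exit from the boundary layer}
Let $\tau_\veps\leq\tau$ be the exit time from $U_\veps$.

\begin{lem}\label{exit}
There exist $c,C>0$ such that for all $x\in D$ and $\veps,t,\ell>0$:
\begin{itemize}
\item[(i)] $\PP_x(\tau_\veps>t)\leq Ce^{-ct/\veps^2}$.
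\item[(ii)] $\PP_x(|X_s-x|\geq\ell\ \text{for some}\ s<\tau_\veps)\leq Ce^{-c\ell/\veps}$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{porous} and the lower bound in Fact \ref{gauss}, there exists $c'\in(0,1)$ such that $\PP_y(X_{\veps^2}\notin U_\veps)\geq c'$ for all $y$ and $\veps$. The Markov property gives $\PP_x(\tau_\veps>m\veps^2)\leq(1-c')^m$ for each integer $m\geq0$, which proves (i). The event in (ii) implies that either $\tau_\veps>\ell\veps$ or $\sup_{s\leq\ell\veps}|X_s-x|\geq\ell$. Thus, (ii) follows from (i) and \eqref{disp}.
\end{proof}

\begin{lem}\label{ground}
Let $D$ be quasi-bounded. The bottom $\lambda$ of the Dirichlet spectrum of $-L$ is a simple eigenvalue, with a positive continuous eigenfunction $\varphi\in L^2(D)$. Moreover, $\varphi\geq e^{-C(1+k)}$ on $D$ for some $C>0$.
\end{lem}
\begin{proof}
Let $\veps>0$. By Lemma \ref{porous}, each ball $B$ of radius $\veps/c_0$ that is far enough from the origin contains a ball of radius $\veps$ disjoint from $D$. By Poincar\'e's inequality, $\int_Bf^2\leq C\veps^2\int_B|\nabla f|^2$ for each $f\in W_0^{1,2}(D)$ extended by zero. Summing over a cover of bounded multiplicity, we find $r>0$ such that $\int_{\{|x|>r\}}f^2\leq C\veps^2\int|\nabla f|^2$ for all such $f$. Together with Rellich's theorem, this shows that $W_0^{1,2}(D)$ embeds compactly in $L^2(D)$. Thus, the spectrum is discrete. As $D$ is connected, the first eigenvalue is simple and has a positive eigenfunction. The lower bound follows from Fact \ref{harnack}.
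\end{proof}

\subsection{Proof of Theorem \ref{main2}: sufficiency}

\begin{proof}[Proof of {\rm(ii)$\Rightarrow$(i)}]
The function $\rho$ is integrable and eventually monotone, so it tends to $0$ and $D$ is quasi-bounded. Let $\lambda,\varphi$ be as in Lemma \ref{ground}. Put $\veps_j:=2^{-j}s_0$, $D_j:=\{\delta\geq\veps_j\}$ and $\kappa_j:=C(1+\kappa(\veps_j))$, where $C$ is such that $\varphi\geq e^{-\kappa_j}$ on $D_j$. With the constant $c$ of Lemma \ref{exit}, define
$$
\nu_j:=c^{-1}\veps_j^2(j+\kappa_{j+1}).
$$
By Lemma \ref{dini}(iii), $\sum_j\nu_j<\infty$. Fix $T>0$ and choose $p\geq1$ such that $\sum_{j\geq p}\nu_j<T/2$. For $j\geq p$ put $t_j:=T/2+\sum_{p\leq i<j}\nu_i<T$.

Let $f\geq0$ satisfy $\|f\|_{L^2}=1$ and define $u(t,x):=e^{\lambda t}P_tf(x)$. By Fact \ref{gauss}, $u\leq M$ on $[T/2,T]\times D$, where $M$ does not depend on $f$. We claim: {\em There exists a bounded sequence $(A_j)_{j\geq p}$, independent of $f$, such that $u\leq A_j\varphi$ on $[t_j,T]\times D_j$.}

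Take $A_p:=Me^{\kappa_p}$. Assume the inequality for $j$, and let $t\in[t_{j+1},T]$ and $x\in D_{j+1}$. Put $S:=\min\{\tau_{\veps_j},\nu_j\}$. By the strong Markov property,
$$
u(t,x)=\EE_x[e^{\lambda S}u(t-S,X_S);\,S<\tau]\qquad\text{and}\qquad\varphi(x)=\EE_x[e^{\lambda S}\varphi(X_S);\,S<\tau].
$$
We have $t-S\in[t_j,T]$. If $S<\tau$ and $\tau_{\veps_j}\leq\nu_j$, then $X_S\in D_j$, so $u(t-S,X_S)\leq A_j\varphi(X_S)$. Consequently, by Lemma \ref{exit}(i),
\begin{align*}
u(t,x)&\leq A_j\varphi(x)+e^{\lambda T}M\,\PP_x(\tau_{\veps_j}>\nu_j)\\
&\leq A_j\varphi(x)+Ce^{\lambda T}Me^{-j}e^{-\kappa_{j+1}}\leq(A_j+Ce^{\lambda T}Me^{-j})\varphi(x).
\end{align*}
The claim follows with $A_{j+1}:=A_j+Ce^{\lambda T}Me^{-j}$.

Let $A:=\sup_jA_j$. We have shown that $P_Tf\leq A\varphi$ on $D$ for all $f$ as above. Hence $\|p_T(x,\cdot)\|_{L^2}\leq A\varphi(x)$ for each $x\in D$. By the semigroup property and the Cauchy--Schwarz inequality, $p_{2T}(x,y)\leq A^2\varphi(x)\varphi(y)$. As $T>0$ is arbitrary, \eqref{iu} holds.
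\end{proof}

\subsection{Proof of Theorem \ref{main2}: necessity}
The idea is that the diffusion conditioned to reach a fixed ball needs a time of order $r\rho(r)$ to cross the annulus of radius $r$, whereas intrinsic ultracontractivity lets it come in from infinity in bounded time.

\begin{proof}[Proof of {\rm(i)$\Rightarrow$(ii)}]
Suppose that \eqref{iu} holds and that $\int_0^\infty\rho=\infty$. In particular, $D$ is unbounded. The definable function $r^2\rho(r)$ is unbounded, because otherwise $\rho$ would be integrable. Hence it is eventually non-decreasing, that is,
\begin{equation}\label{doubling}
\rho(br)\geq b^{-2}\rho(r)\qquad\text{for $b\geq1$ and large $r$.}
\end{equation}
We will reach a contradiction in four steps.

\noindent{\sc Step 1. Two hitting functions.} Let $B_0\subset D$ be a closed ball and $\sigma$ its hitting time. Define
$$
g(x):=\PP_x(\sigma<\tau)\qquad\text{and}\qquad h(x):=\EE_x[e^{-\sigma};\,\sigma<\tau].
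$$
By Fact \ref{lower}, $h(x)\geq e^{-1}\int_{B_0}p_1(x,y)\,dy\geq c\varphi(x)$. As $P_t\varphi\leq\varphi$, optional stopping gives $\varphi\geq g\min_{B_0}\varphi$. Thus,
\begin{equation}\label{comp}
c\varphi\leq h\leq g\leq C\varphi\qquad\text{on $D$.}
\end{equation}

\noindent{\sc Step 2. A first bound for $\rho$.} We claim: {\em $r\rho(r)\to0$ as $r\to\infty$.}

Let $x\in D$ and $0<b\leq\delta(x)$. Take a smooth function $f\geq0$ with support in $B(x,b)$ such that $\|f\|_{L^2}=1$ and $\|\nabla f\|_{L^2}\leq C/b$. By the spectral theorem, Jensen's inequality and \eqref{iu},
\begin{equation}\label{test}
e^{-Ct/b^2}\leq\langle P_tf,f\rangle\leq C_t\Big(\int f\varphi\Big)^2\leq C_t\int_{B(x,b)}\varphi^2.
\end{equation}
As $\varphi\in L^2(D)$, the set $\{\delta\geq b\}$ is bounded for each $b>0$. Thus, $D$ is quasi-bounded, and $\rho$ is eventually non-increasing with limit $0$.

Let $r$ be large and let $y\in D$ satisfy $|y|\geq2r$. The closed ball of center $y$ and radius $r$ does not meet $B_0$, and its intersection with $D$ is contained in $U_{2\rho(r)}$. By \eqref{comp} and Lemma \ref{exit}(ii),
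$$
\varphi(y)\leq Cg(y)\leq Ce^{-cr/\rho(r)}.
$$
Apply \eqref{test} to a point $x$ such that $|x|=3r$ and $b:=\delta(x)=\rho(3r)$. By \eqref{doubling}, $\rho(r)/9\leq b\leq1$. Taking logarithms, we obtain
$$
c\,r\rho(r)\leq Ct+\rho(r)^2\log(CC_t),
$$
where $c$ and $C$ do not depend on $t$ and $r$. Let first $r\to\infty$ and then $t\to0$ to get the claim.

\noindent{\sc Step 3. Crossing one annulus.} Let $\zeta>0$ be a small number that will be fixed in {\sc Step 4}, and let $\eta,r_1$ be given by Lemma \ref{cheap}. For $r\geq r_1$ consider the non-empty compact subset of $D$
$$
\Omega_r:=\{x:\ r\leq|x|\leq2r,\ \delta(x)\geq\eta\rho(|x|)\}
$$
and put $\alpha(r):=\sup_{\Omega_r}h/g$. We claim: {\em There exist $c_1,C_1>0$, independent of $\zeta$ and $\eta$, such that for large $r$ and each $x\in\Omega_{4r}$}
\begin{equation}\label{cross}
h(x)\leq e^{-\eta r\rho(r)}\alpha(r)g(x)+C_1\exp\Big(-\frac{c_1r}{\eta\rho(r)}\Big).
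\end{equation}

We may assume that $B_0\subset B(0,r)$ and that $\rho$ is non-increasing on $[r,\infty)$. Let $S$ be the hitting time of $\Omega_r$ and put $s:=\eta r\rho(r)$. We split the event $\{\sigma<\tau\}$ into three parts.

\noindent{\sc Case 1.} $S<s$. The path starts at distance at least $2r$ from $\Omega_r$. By \eqref{disp} the probability of this event is at most $Ce^{-cr^2/s}=Ce^{-cr/(\eta\rho(r))}$.

\noindent{\sc Case 2.} $S>\sigma$. Before time $\sigma$ the path reaches the sphere of radius $3r/2$, for the first time at a point $y$. Afterwards it moves to distance $r/2$ from $y$ without leaving $D$ and without meeting $\Omega_r$. During this motion it stays in $\{r\leq|x|\leq2r\}$, and therefore in $U_{\eta\rho(r)}$. By the strong Markov property and Lemma \ref{exit}(ii), the probability of this event is at most $Ce^{-cr/(\eta\rho(r))}$.

\noindent{\sc Case 3.} $s\leq S<\sigma$. By the strong Markov property, the contribution of this event to $h(x)$ is
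\begin{align*}
\EE_x[e^{-S}h(X_S);\,s\leq S<\min\{\sigma,\tau\}]&\leq e^{-s}\alpha(r)\,\EE_x[g(X_S);\,S<\min\{\sigma,\tau\}]\\
&\leq e^{-s}\alpha(r)g(x).
\end{align*}

The sum of the three contributions gives \eqref{cross}.

\noindent{\sc Step 4. Iteration towards infinity.} By \eqref{comp} and Lemma \ref{ground} we have $g\geq c_2e^{-C_2k}$ on $D$, where $c_2,C_2$ do not depend on $\zeta$. If $r$ is large and $x\in\Omega_{4r}$, then $|x|\leq8r$ and, by \eqref{doubling}, $\rho(|x|)\geq\rho(r)/64$. Thus, Lemma \ref{cheap} yields
$$
g(x)\geq c_2\exp\Big(-\frac{512\,C_2\zeta\,r}{\eta\rho(r)}\Big).
$$
We fix $\zeta:=c_1/(1024\,C_2)$. Dividing \eqref{cross} by $g(x)$, we obtain for all $r\geq r_2$, with $r_2$ large enough,
$$
\alpha(4r)\leq e^{-\eta r\rho(r)}\alpha(r)+\frac{C_1}{c_2}\exp\Big(-\frac{c_1r}{2\eta\rho(r)}\Big).
$$
Write this inequality for $r=4^jr_2$ in the form $\alpha_{j+1}\leq e^{-w_j}\alpha_j+\beta_j$. We have $\sum_j\beta_j<\infty$, because $\rho$ is bounded. We also have $\sum_jw_j=\infty$, because $\int_r^{4r}\rho\leq3r\rho(r)$ and $\rho$ is not integrable. By \eqref{comp} there exists $c_3>0$ such that $c_3\leq\alpha_j\leq1$ for all $j$. Consequently,
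$$
c_3(1-e^{-w_j})\leq\alpha_j-\alpha_{j+1}+\beta_j.
$$
The right-hand sides have bounded partial sums, whereas the series of the left-hand sides diverges. This contradiction completes the proof.
\end{proof}

\subsection{Application 2: Semialgebraic and planar domains}

\begin{proof}[Proof of Corollary {\em\ref{simple}}]
(i) The semialgebraic function $\rho$ is either eventually zero or asymptotic to $cr^\beta$ for some $c>0$ and some rational number $\beta$. Thus, it is integrable if and only if $r\rho(r)\to0$, and we apply Theorem \ref{main2}.

(ii) By Theorem \ref{main2} we have to show that $D$ has finite area if and only if $\rho$ is integrable. We may assume that $D$ is unbounded. The intersection of $D$ with the circle of radius $r$ has length at least $\min\{2\rho(r),2\pi r\}$. As $\rho(r)\leq\rho(0)+r$, this length is at least $2\rho(r)$ for large $r$. Hence $\rho$ is integrable if the area is finite.

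Conversely, let $\rho$ be integrable, so that it is eventually non-increasing with limit $0$. For large $r$, each point of $D\cap\{r\leq|x|\leq2r\}$ is at distance at most $\rho(r)$ from $\partial D\cap[-3r,3r]^2$. By Lemma \ref{cover} with $m:=\lceil r/\rho(r)\rceil$, the latter set is covered by at most $Cr/\rho(r)$ squares of side at most $6\rho(r)$. Thus, the area of $D\cap\{r\leq|x|\leq2r\}$ is at most $Cr\rho(r)\leq2C\int_{r/2}^r\rho$. Summing over the large powers of $2$, we conclude that $D$ has finite area.
\end{proof}

\begin{examples}
(i) In dimension three, finiteness of the volume is neither sufficient nor necessary. The horn $\{x_1>0,\ (x_2^2+x_3^2)^2(1+x_1)^3<1\}$ has finite volume and $\rho(r)\sim r^{-3/4}$, so its heat semigroup is not intrinsically ultracontractive. The sheet $\{|x_3|(1+x_1^2+x_2^2)<1\}$ has infinite volume and $\rho(r)\sim r^{-2}$, so its heat semigroup is intrinsically ultracontractive.

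(ii) Beyond the semialgebraic case, the integral in Theorem \ref{main2} cannot be replaced by the condition $r\rho(r)\to0$. The domain $\{x_1>2,\ |x_2|\,x_1(\log x_1)^\beta<1\}$ is definable in the real exponential field and satisfies this condition for each $\beta>0$. Its heat semigroup is intrinsically ultracontractive only for $\beta>1$.\fin
\end{examples}

\end{document}
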